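\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\al{\alpha}
\newcommand\be{\beta}
\newcommand\ka{\varkappa}
\newcommand\La{\Lambda}
\newcommand\la{\lambda}
\newcommand\si{\sigma}
\newcommand\eps{\varepsilon}
\newcommand\om{\omega}
\newcommand\wt{\widetilde}
\newcommand\X{\mathcal X}
\newcommand\A{\mathcal A}
\newcommand\W{\mathcal W}
\newcommand\sfa{\mathsf a}
\newcommand\sfb{\mathsf b}
\newcommand\sfc{\mathsf c}
\newcommand\sfd{\mathsf d}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The heat current in the KMP chain]{The heat current in the
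Kipnis--Marchioro--Presutti chain:\\ a proof of the Derrida--Gerschenfeld formula}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The Kipnis--Marchioro--Presutti chain is a model of heat conduction in which
neighboring sites of $\Z$ repeatedly share their energy at random. Let the two
halves of the chain start at different temperatures, and let $Q_t$ be the
energy that crosses the origin by time $t$. In 2009, Derrida and Gerschenfeld
used macroscopic fluctuation theory to predict an explicit formula for the
large deviations of $Q_t$.

We prove this prediction. For arbitrary temperatures we obtain: (1) the limit
of $t^{-1/2}\log\E e^{\chi Q_t}$; (2) a large deviation principle for
$Q_t/\sqrt t$ on the whole real line; (3) the energy profile that accompanies
an atypical current. The proof needs neither the Bethe ansatz nor a dynamical
large deviation principle. A Markov intertwiner replaces the chain by a pair of
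bounded monotone processes running in opposite directions of time. The
scattering matrix of this pair satisfies a Lax equation up to a negligible
error, and this leads to a scalar factorization problem.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sect1}

We begin with the history of the problem and the definition of the model. The
results are Theorems \ref{thm1.A} and \ref{thm1.B}. After stating them we
explain how they are proved and what is taken from earlier work.

\subsection{Preliminaries: the current across a step}

Take a diffusive system on the line with one conserved quantity, and prepare
its two halves in two equilibrium states. The amount $Q_t$ that crosses the
origin by time $t$ lives on the scale $\sqrt t$. Atypical values of
$Q_t/\sqrt t$ should have probabilities exponentially small in $\sqrt t$, and
the problem is to find the exponent.

For the symmetric simple exclusion process this was done by Derrida and
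Gerschenfeld \cite{DG1} by means of the Bethe ansatz; see also
Imamura--Mallick--Sasamoto \cite{IMS}. In a second paper \cite{DG2}, Derrida
and Gerschenfeld studied the question within macroscopic fluctuation theory
\cite{MFT}. They noticed that a formal change of variables relates the
variational problem for the exclusion process to the one for the heat
conduction model of Kipnis, Marchioro, and Presutti \cite{KMP} (KMP for short).
This gave them an explicit prediction for the KMP chain, for which no Bethe
ansatz solution is known.

There are two obstacles to making their derivation rigorous. First, it
presupposes a dynamical large deviation principle. For the KMP chain,
Bertini--Gabrielli--Lebowitz \cite{BGL} derived one at a physical level of
rigor. The standard proof does not apply, because the mobility is quadratic in
the energy while the equilibrium distribution has only exponential tails; see
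Heydecker \cite{Hey}. Second, the variational problem is not convex, so an
explicit critical point need not be the optimizer.

\subsection{The KMP chain and the Gamma link}

Fix $\al>0$. The letter $\be$ always denotes a random variable with the
Beta$(\al,\al)$ distribution on $[0,1]$. A configuration is a sequence of
energies $\zeta=(\zeta_j)\in\R_+^\Z$. Every bond $(j,j+1)$ rings at rate $1$.
At a ring we draw a fresh copy of $\be$, called the \emph{mark} of the ring,
and make the substitution
$$
(\zeta_j,\zeta_{j+1})\mapsto
\big(\be(\zeta_j+\zeta_{j+1}),\;(1-\be)(\zeta_j+\zeta_{j+1})\big).
$$
The original model is the case $\al=1$. The bonds that do not ring during
$[0,t]$ cut $\Z$ into finite blocks, so the process $\zeta(t)$ is well defined.
Let $Q_t$ be the net energy passed from site $0$ to site $1$ during $[0,t]$.

For a sequence of temperatures $\tau=(\tau_j)$, let $\La(\tau,\,\cdot\,)$ be
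the product of the Gamma distributions with shape $\al$ and scales $\tau_j$. We
call the Markov kernel $\La$ the \emph{Gamma link}. If $f$ is finitely
supported and $\tau_jf_j<1$ for all $j$, then
\begin{equation}\label{eq1.A}
\int\La(\tau,d\zeta)\,e^{\sum f_j\zeta_j}=\prod_j(1-\tau_jf_j)^{-\al}.
\end{equation}
We fix $T_-,T_+>0$, set $T_j=T_-$ for $j\le0$ and $T_j=T_+$ for $j\ge1$, and
give $\zeta(0)$ the law $\La(T,\,\cdot\,)$.

\subsection{Main results}

For $\chi$ in the interval $J:=(-1/T_+,\,1/T_-)$ put
\begin{equation}\label{eq1.B}
\om(\chi):=1-(1-\chi T_-)(1+\chi T_+)=\chi(T_--T_+)+\chi^2T_-T_+ .
\end{equation}
Thus $J$ is the set where $\om(\chi)<1$. For $\om<1$ define
\begin{equation}\label{eq1.C}
\nu_\om(x):=-\frac1{2\pi}\int_\R e^{-ikx}\log\big(1-\om e^{-k^2/2}\big)\,dk,
\qquad F(\om):=\nu_\om(0).
\end{equation}
For $|\om|<1$ one has $F(\om)=(2\pi)^{-1/2}\sum_{n\ge1}n^{-3/2}\om^n$.

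\begin{theorem}\label{thm1.A}
{\rm(i)} For every $\chi\in J$,
$$
\lim_{t\to\infty}\frac1{\sqrt t}\log\E\, e^{\chi Q_t}=\al F(\om(\chi)).
$$

{\rm(ii)} The variables $Q_t/\sqrt t$ satisfy the large deviation principle on
$\R$ with speed $\sqrt t$ and rate function
$I(x)=\sup_{\chi\in J}\{\chi x-\al F(\om(\chi))\}$.
\end{theorem}

Up to normalization, claim (i) is the prediction of \cite{DG2}. The second
theorem describes the chain under the tilted law
$d\PP^\chi_t:=e^{\chi Q_t}d\PP/\E e^{\chi Q_t}$. Put
$\ka:=T_+-T_--\chi T_-T_+$.

\begin{theorem}\label{thm1.B}
Let $\chi\in J$ and $\om=\om(\chi)\ne0$. There is a unique function
$y_\om\in L^1(0,\infty)$ such that
\begin{equation}\label{eq1.D}
1-i\om k\int_0^\infty e^{ikx}y_\om(x)\,dx
=\exp\int_0^\infty(1-e^{ikx})\nu_\om(x)\,dx,\qquad k\in\R .
\end{equation}
Set
$$
\tau^\chi(x):=\begin{cases}
T_-+\ka(1-\chi T_-)\,y_\om(-x),& x<0,\\
T_+-\ka(1+\chi T_+)\,y_\om(x),& x>0.
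\end{cases}
$$
Then, for every continuous compactly supported $\varphi$,
$$
\frac1{\sqrt t}\sum_j\varphi(j/\sqrt t)\,\zeta_j(t)\longrightarrow
\al\int_\R\varphi(x)\tau^\chi(x)\,dx
\quad\text{in $\PP^\chi_t$-probability.}
$$
\end{theorem}

Both theorems are proved in Section \ref{sect6}.

\subsection{The method: an intertwiner and an approximate Lax equation}

We use a Markov intertwiner, as do Borodin and Olshanski
\cite{BO12}, \cite{BO13}. They study a process through a Markov kernel, or
link, that intertwines it with a more tractable process. In \cite{BO13} the
computations are done on exponential functions, whose images under the links
are explicit. The same is true of the Gamma link, by \eqref{eq1.A}.

De Masi, Ferrari, and Gabrielli \cite{DFG} discovered that $\La$ intertwines
the KMP chain with a process of ``hidden temperatures'', which we call the
averaging process; for general $\al$ see Giardin\`a--Redig--van Tol \cite{GRT}.
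We extend this relation to the semigroup tilted by the current. The result is
an identity
$$
\E\,e^{\chi Q_t}=\E\,D\big(v(t-s),u(s)\big),\qquad 0\le s\le t,
$$
where $u$ and $v$ are independent averaging processes started from a step, and
$D$ is an explicit positive product. Both $u$ and $v$ are monotone sequences
with values in $[0,1]$. The unbounded energies, which cause the first obstacle,
have disappeared.

The weight $D$ defines, for each $s$, a probability measure on pairs $(v,u)$.
To such a pair we attach a $2\times2$ scattering matrix. The generator does not
act on this matrix by an exact Lax equation. However, the defect is quadratic
in the increments of $u$ and $v$, and its total effect over time $t$ tends to
zero. One entry of the matrix is known at $s=0$, another is known at $s=t$, and
the determinant is $1$. This yields a factorization problem for the limit
profile. For $\om>0$ its solution is unique by positivity. For $\om<0$ we
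exclude all solutions but one by the convexity of a generating function. This
removes the second obstacle.

\subsection{Comments}

The passage from scattering data to a scalar factorization problem is borrowed
from the physics literature. There it was applied to the macroscopic
Euler--Lagrange equations by Bettelheim--Smith--Meerson \cite{BSM} and
Mallick--Moriya--Sasamoto \cite{MMS}, following the work of Krajenbrink and Le
Doussal \cite{KL} on the KPZ equation (see Tsai \cite{Tsai} for a rigorous
treatment of the latter). Our boundary conditions correspond to those of
\cite{MMS}. A closed Wiener--Hopf equation for the tilted profile was first
proposed by Grabsch, Poncet, Rizkallah, Illien, and B\'enichou \cite{GPRIB};
Theorem \ref{thm1.B} establishes a description of this kind for the KMP chain.

The Lax matrix below is that of the Heisenberg magnet \cite{FT}, and the
telescoping in Section \ref{sect4} goes back to Sutherland \cite{Suth}. Lemma
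\ref{lem2.A} expresses the $SU(1,1)$ symmetry of the model, for which see
Giardin\`a--Kurchan--Redig--Vafayi \cite{GKRV}. The new points are that the
scattering argument can be run on the microscopic chain itself, and that the
correct solution can then be identified.

We know of no earlier proof that the limit in Theorem \ref{thm1.A} exists when
$\om\ne0$. Recent rigorous work on related large deviations concerns other
questions: pathological trajectories in dimension $d\ge2$ \cite{Hey}, and the
limit of large spin on a finite lattice \cite{GS}. We do not prove a dynamical
large deviation principle, and we do not treat the deterministic initial
condition considered in \cite{BSM}.

\subsection{Organization of the paper}

Section \ref{sect2} contains the exact identities, including the intertwining
relation. Section \ref{sect3} collects a priori estimates. In Section
\ref{sect4} we follow the evolution of the scattering matrix, and in Section
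\ref{sect5} we analyze the factorization problem. Section \ref{sect6} completes
the proofs. Section \ref{sect7} carries the formula over to the particle
version of the chain.

\section{The averaging process}\label{sect2}

\subsection{Two identities for a single bond}

Given real numbers $u,u',v,v'$, write
$$
U=\be u+(1-\be)u',\qquad V=\be'v+(1-\be')v',
$$
where $\be'$ is an independent copy of $\be$. Let $H(v,u)$ be affine in each of
its two variables and positive on the relevant rectangle. Define the weights
\begin{equation}\label{eq2.A}
w=\left(\frac{H(v,u)H(v',u')}{H(v,U)H(v',U)}\right)^{\al},\qquad
\wt w=\left(\frac{H(v,u)H(v',u')}{H(V,u)H(V,u')}\right)^{\al}.
\end{equation}

\begin{lemma}\label{lem2.A}
{\rm(i)} We have $\E w=\E\wt w$. Equivalently,
\begin{equation}\label{eq2.B}
\E\big(H(v,U)H(v',U)\big)^{-\al}=\E\big(H(V,u)H(V,u')\big)^{-\al}.
\end{equation}

{\rm(ii)} Let $\ell$ be an affine function, positive at $u$ and $u'$, and let
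$m$ be an affine function divided by $\ell$. Under the weight
$\big(\ell(u)\ell(u')/\ell(U)^2\big)^\al$, which has mean $1$, the variable
$m(U)$ has the same law as $\be m(u)+(1-\be)m(u')$ has without the weight.
\end{lemma}

\begin{proof}
(i) For $x,y>0$ write
$$
(xy)^{-\al}=\Gamma(\al)^{-2}\iint_{\R_+^2}
e^{-x\zeta-y\zeta'}(\zeta\zeta')^{\al-1}d\zeta\,d\zeta'
$$
and pass to the variables $\zeta+\zeta'$ and $\zeta/(\zeta+\zeta')$. This gives
$(xy)^{-\al}=\E(\be x+(1-\be)y)^{-2\al}$. Hence both sides of \eqref{eq2.B}
equal $\E H(V,U)^{-2\al}$.

(ii) Put $\hat\be=\be\ell(u)/\ell(U)$. Then
$1-\hat\be=(1-\be)\ell(u')/\ell(U)$ and $m(U)=\hat\be m(u)+(1-\hat\be)m(u')$.
The map $\be\mapsto\hat\be$ multiplies $\be/(1-\be)$ by a constant, so it
preserves the measure $d\be/(\be(1-\be))$. Finally,
$(\hat\be(1-\hat\be))^\al$ equals $(\be(1-\be))^\al$ times the weight.
\end{proof}

\subsection{Definition and self-duality}

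Consider real sequences $u=(u_j)_{j\in\Z}$ that are constant on
$\{j\le-n\}$ and on $\{j>n\}$ for some $n\ge0$. The least such $n$ is the
\emph{width} $|u|$. In the \emph{averaging process}, a ring of the bond
$(j,j+1)$ replaces both $u_j$ and $u_{j+1}$ by $\be u_j+(1-\be)u_{j+1}$. We
denote the resulting sequence by $u^{(j)}$, so the generator is
$$
Lf(u)=\sum_j\E\big[f(u^{(j)})-f(u)\big].
$$
The values stay in any interval that contains the initial ones, and monotone
sequences stay monotone.

At most $2|u|+1$ bonds can change $u$. The width increases by at most $1$ at a
time, and it does so at rate at most $2$. Hence its running maximum has all
exponential moments, and Dynkin's formula applies to every function that grows
at most exponentially in the width. All functions below are of this kind. In
particular, for two independent averaging processes,
\begin{equation}\label{eq2.C}
\frac d{ds}\,\E f\big(v(t-s),u(s)\big)=\E\,(L_u-L_v)f\big(v(t-s),u(s)\big).
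\end{equation}

\begin{proposition}\label{prop2.A}
Let $u(0)$ and $v(0)$ take values in two compact intervals on whose product $H$
is positive. Let $c_j>0$ be such that $c_jH(v_j(0),u_j(0))=1$ for large $|j|$,
and put $D(v,u)=\prod_j(c_jH(v_j,u_j))^{-\al}$. Then
$\E D(v(t-s),u(s))$ does not depend on $s\in[0,t]$.
\end{proposition}

\begin{proof}
Let $w_j,\wt w_j$ be the weights \eqref{eq2.A} for the bond $(j,j+1)$. They are
the factors by which $D$ is multiplied when $u$, respectively $v$, is updated
at this bond. Thus $(L_u-L_v)D=D\sum_j(\E w_j-\E\wt w_j)=0$.
\end{proof}

\subsection{Reduction to one parameter}

Let $\X$ be the set of nondecreasing sequences that equal $0$ far to the left
and $1$ far to the right. Let $\si\in\X$ be the step,
$\si_j=\mathbf1_{\{j\ge1\}}$. From now on, $u(t)$ and $v(t)$ are independent
averaging processes started from $\si$. For $a,b<1$ and $u\in\X$ set
$$
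G_{a,b}(u)=\prod_{j\le0}(1-au_j)^{-\al}\prod_{j\ge1}\big(1-b(1-u_j)\big)^{-\al},
\qquad Z_t(\om)=\E\,G_{\om,0}(u(t)).
$$

\begin{proposition}\label{prop2.B}
Let $1-\om=(1-a)(1-b)$, $\ell(x)=1-b(1-x)$, and $m(x)=x/\ell(x)$. Let $m$ act
on $\X$ coordinatewise. Then, for every $f\ge0$,
$$
\E\big[G_{a,b}(u(t))\,f(m(u(t)))\big]=\E\big[G_{\om,0}(u(t))\,f(u(t))\big].
$$
\end{proposition}

\begin{proof}
Put
$h(u)=\prod_{j\le0}(\ell(u_j)/\ell(0))^{-\al}\prod_{j\ge1}\ell(u_j)^{-\al}$.
A ring multiplies $h$ by the weight from Lemma \ref{lem2.A}(ii). Condition on
the ring times and apply that lemma successively to the finitely many rings in
a block containing the sites $0$ and $1$. Since $h(\si)=1$ and $m(\si)=\si$, we
get
$$
\E[h(u(t))\,g(m(u(t)))]=\E\,g(u(t))\qquad\text{for every } g\ge0.
$$
Take $g=G_{\om,0}f$. We have $G_{a,b}=h\cdot(G_{\om,0}\circ m)$, because
$\ell(x)-\om x=(1-b)(1-ax)$.
\end{proof}

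For later use we note that
\begin{equation}\label{eq2.D}
\frac{m(x)}{1-\om m(x)}=\frac{x}{(1-b)(1-ax)},\qquad
\frac{1-m(x)}{1-\om}=\frac{1-x}{(1-a)\,\ell(x)} .
\end{equation}

\subsection{The intertwining relation for the current}

For $u\in\X$ define
\begin{equation}\label{eq2.E}
y_j(u)=\frac{u_j}{1-\om u_j}\quad(j\le0),\qquad
y_j(u)=\frac{1-u_j}{1-\om}\quad(j\ge1).
\end{equation}
These numbers lie in $[0,1/(1-\om)]$, and they do not increase as $j$ moves
away from the bond $(0,1)$ in either direction.

\begin{proposition}\label{prop2.C}
Let $\chi\in J$ and $\om=\om(\chi)$. Put
$\tau_j(u)=T_-+\ka(1-\chi T_-)y_j(u)$ for $j\le0$ and
$\tau_j(u)=T_+-\ka(1+\chi T_+)y_j(u)$ for $j\ge1$. Then, for every
$\varphi\ge0$,
\begin{equation}\label{eq2.F}
\E\big[e^{\chi Q_t}\varphi(\zeta(t))\big]
=\E\big[G_{\om,0}(u(t))\,(\La\varphi)(\tau(u(t)))\big].
\end{equation}
In particular, $\E e^{\chi Q_t}=Z_t(\om)$.
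\end{proposition}

For $\chi=0$ this is the intertwining relation of \cite{DFG}, \cite{GRT}.

\begin{proof}
It suffices to take $\varphi(\zeta)=\exp\sum f_j\zeta_j$ with $f$ finitely
supported and small. A ring turns the linear form
$g_j\zeta_j+g_{j+1}\zeta_{j+1}$ into
$(\be g_j+(1-\be)g_{j+1})(\zeta_j+\zeta_{j+1})$. Summing over a large finite
block whose boundary bonds do not ring, we obtain
\begin{equation}\label{eq2.G}
\chi Q_t+\sum_jf_j\zeta_j(t)=\sum_j(g_j-\chi\si_j)\zeta_j(0),
\end{equation}
where $g$ comes from $\chi\si+f$ by applying the averaging updates in reverse
chronological order. So $g$ is independent of $\zeta(0)$ and is distributed as
the averaging process at time $t$ started from $\chi\si+f$.

Put $p_j=1/T_j+\chi\si_j$. Since $\chi\in J$ and $f$ is small, all values of
$p$ exceed all values of $g$ by a positive constant. Let $p(t)$ be the
averaging process started from $p$. By \eqref{eq1.A} and Proposition
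\ref{prop2.A} with $H(p,g)=p-g$ and $c_j=T_j$, the left side of \eqref{eq2.F}
equals
$$
\E\prod_j\big(T_j(p_j-g_j)\big)^{-\al}
=\E\prod_j\big(T_j(p_j(t)-\chi\si_j-f_j)\big)^{-\al}.
$$
We may take $p(t)=1/T_--\ka\,u(t)/(T_-T_+)$. Put $a=\ka/T_+$ and
$b=-\ka/T_-$, so that
$$
1-a=\frac{T_-}{T_+}(1+\chi T_+),\qquad 1-b=\frac{T_+}{T_-}(1-\chi T_-),\qquad
(1-a)(1-b)=1-\om .
$$
The last expectation becomes
$\E\big[G_{a,b}(u(t))\prod_j(1-\hat\tau_jf_j)^{-\al}\big]$, where
$\hat\tau_j=T_-/(1-au_j(t))$ for $j\le0$ and $\hat\tau_j=T_+/\ell(u_j(t))$ for
$j\ge1$. By \eqref{eq2.D}, $\hat\tau=\tau(m(u(t)))$. It remains to apply
Proposition \ref{prop2.B} and \eqref{eq1.A}.
\end{proof}

\section{A priori estimates}\label{sect3}

In Sections \ref{sect3} and \ref{sect4} we fix $\om<1$ and assume $t\ge1$. The
constants $C,c>0$ may depend on $\al$ and $\om$, but not on $t$. We take
$$
H(v,u)=1-\om(1-v)u,\qquad D(v,u)=\prod_jH(v_j,u_j)^{-\al}\quad(v,u\in\X).
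$$
Then $D(\si,u)=G_{\om,0}(u)$. By Proposition \ref{prop2.A}, for each
$s\in[0,t]$ the formula
$$
\langle f\rangle_s:=Z_t(\om)^{-1}\,\E\big[(Df)(v(t-s),u(s))\big]
$$
defines a probability measure on $\X\times\X$. Under $\langle\cdot\rangle_0$ we
have $u=\si$, and under $\langle\cdot\rangle_t$ we have $v=\si$. Write
$$
\nabla u_j=u_{j+1}-u_j,\qquad R(u)=\sum_j(\nabla u_j)^2,\qquad
W(u)=\sum_j|u_j-\si_j| ,
$$
and $\W=(W(u)+W(v))/\sqrt t$. On $\X$ we have $\sum_j\nabla u_j=1$ and
$R\le1$.

We will use the following fact, which is proved by integrating a mixed second
derivative:
\begin{equation}\label{eq3.A}
\begin{gathered}
\text{a smooth function of $(v,v',u,u')\in[0,1]^4$ that vanishes}\\
\text{for $v=v'$ and also for $u=u'$ is $O(|v'-v|\,|u'-u|)$.}
\end{gathered}
\end{equation}

\subsection{Exponential moments}

\begin{proposition}\label{prop3.A}
For $0\le s\le t$ we have $|\log Z_s(\om)|\le C\sqrt t$. Moreover,
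$$
\E\,e^{cW(u(s))}\le e^{C\sqrt t},\qquad
\E\exp\Big(c\int_0^tR(u(s))\,ds\Big)\le e^{C\sqrt t}.
$$
\end{proposition}

\begin{proof}
Step 1. The mean $\E u_j(s)$ solves the heat equation of a symmetric random
walk $X_s$ with variance $s$. So $\E W(u(s))=\E|X_s|\le\sqrt s$. If $\om\le0$,
Jensen's inequality gives $-\al|\om|\sqrt s\le\log Z_s(\om)\le0$.

Step 2. Let $\om>0$; then $Z_s(\om)\ge1$. Put $n=\lceil\sqrt t\,\rceil$ and
$\bar v_j=\min(1,\max(0,j/n))$. The function $\E w-1$ vanishes for $u=u'$, and
by Lemma \ref{lem2.A} it also vanishes for $v=v'$. Hence, by \eqref{eq3.A},
$$
L_uD(\bar v,u)\le C\sum_j\nabla\bar v_j\nabla u_j\cdot D(\bar v,u)
\le\frac Cn\,D(\bar v,u).
$$
Since $\bar v\le\si$, we get
$Z_s(\om)\le\E D(\bar v,u(s))\le e^{Cs/n}D(\bar v,\si)\le e^{C\sqrt t}$.

Step 3. We have $\exp\big(\frac\al2\sum_{j\le0}u_j\big)\le G_{1/2,0}(u)$. The
reflection
\begin{equation}\label{eq3.B}
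u\mapsto u^*,\qquad u^*_j=1-u_{1-j},
\end{equation}
preserves the law of $u(s)$. So Step 2 and the Cauchy--Schwarz inequality give
the bound for $W$, with $c=\al/4$.

Step 4. Let $N(u)=\sum_ju_j(1-u_j)\le W(u)$. An update at the bond $(j,j+1)$
changes $N$ by at most $\nabla u_j$, and the mean change is
$\frac{\al}{2\al+1}(\nabla u_j)^2$. Put
$\eta=\min\big(\frac\al4,\frac\al{4\al+2}\big)$. From $e^{-x}\le1-x+x^2$ for
$|x|\le1$ we obtain $Le^{-\eta N}\le-\eta^2Re^{-\eta N}$. Therefore
$$
\E\exp\Big(-\eta N(u(t))+\eta^2\int_0^tR(u(s))\,ds\Big)\le1 .
$$
The Cauchy--Schwarz inequality and Step 3 give the last bound, with
$c=\eta^2/2$.
\end{proof}

\subsection{Estimates under the weighted measures}

\begin{proposition}\label{prop3.B}
For every $K>0$,
$$
\lim_{t\to\infty}\frac1t\int_0^t\big\langle(R(u)+R(v))\,e^{K\W}\big\rangle_s\,ds=0 .
$$
\end{proposition}

\begin{proof}
Choose $p>1$ with $p\om<1$. If $\om\le0$, then $D\le1$. If $\om>0$, Bernoulli's
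inequality bounds $D^p$ by the function $D$ with parameter $p\om$. In both
cases $\E D^p(v(t-s),u(s))\le e^{C\sqrt t}$. By H\"older's inequality, any
event $\mathcal E$ satisfies
\begin{equation}\label{eq3.C}
Z_t(\om)^{-1}\,\E\big[D(v(t-s),u(s))\,\mathbf1_{\mathcal E}\big]
\le e^{C\sqrt t}\,\PP(\mathcal E)^{1-1/p}.
\end{equation}
With Proposition \ref{prop3.A} this gives
$\langle\mathbf1_{\{\W>x\}}\rangle_s\le e^{(C-cx)\sqrt t}$. Hence
$\langle e^{2K\W}\rangle_s$ is bounded, uniformly in $s$ and in large $t$.

By the Markov property and Proposition \ref{prop2.A},
$$
\int_0^t\langle R(u)\rangle_s\,ds
=Z_t(\om)^{-1}\,\E\Big[D(\si,u(t))\int_0^tR(u(s))\,ds\Big].
$$
Apply \eqref{eq3.C} with $s=t$ to the events $\{\int_0^tR>x\sqrt t\}$. By
Proposition \ref{prop3.A}, the right side above is at most $C\sqrt t$. The same
argument with the weight $D(v(t),\si)$ applies to $R(v)$. Since $R\le1$, the
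Cauchy--Schwarz inequality shows that the expression in the proposition is
$O(t^{-1/4})$.
\end{proof}

Now rescale the sequence \eqref{eq2.E}. For $x>0$ put
$$
y^-_t(x)=y_{-\lfloor x\sqrt t\rfloor}(u),\qquad
y^+_t(x)=y_{1+\lfloor x\sqrt t\rfloor}(u).
$$
These functions belong to the closed set $\mathcal Y\subset L^1(0,\infty)$ of
nonincreasing functions with values in $[0,1/(1-\om)]$.

\begin{proposition}\label{prop3.C}
The laws of $y_t^\pm$ under $\langle\cdot\rangle_t$, $t\ge1$, are tight in
$L^1(0,\infty)$.
\end{proposition}

\begin{proof}
We have $G_{\om,0}(u)=G_{0,\om}(u^*)$. By Proposition \ref{prop2.B} with
$(a,b)=(0,\om)$, the sequences $m(u^*)$ and $u$ have the same law under
$\langle\cdot\rangle_t$. By \eqref{eq2.D}, $y_j(m(u^*))=y_{1-j}(u)$ for
$j\le0$. So $y_t^+$ and $y_t^-$ have the same law. In view of Helly's theorem,
it is enough to prove that
\begin{equation}\label{eq3.D}
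\Big\langle\int_{r+1}^\infty y_t^-(x)\,dx\Big\rangle_t\le\frac Cr,\qquad r\ge1.
\end{equation}

Let $\theta=(1-\max(\om,0))/2$ and
$\theta_j=\theta\min\big(1,\max(0,-j)/(r\sqrt t)\big)$. Consider
$$
\hat D(v,u)=\prod_j\big(H(v_j,u_j)-\theta_ju_j\big)^{-\al}.
$$
The contribution of the bond $(j,j+1)$ to $\hat D^{-1}(L_u-L_v)\hat D$ is a
smooth function of $\theta_j,\theta_{j+1}\in[0,\theta]$ and of the four values
of $u$ and $v$ on the bond. It vanishes if $\theta_j=\theta_{j+1}$, by Lemma
\ref{lem2.A}(i). It also vanishes if $\nabla u_j=\nabla v_j=0$. As in
\eqref{eq3.A}, it is therefore $O(|\nabla\theta_j|(\nabla u_j+\nabla v_j))$.
Summing over $j$, we get $|(L_u-L_v)\hat D|\le C\hat D/(r\sqrt t)$.

Since $\hat D(v,\si)=D(v,\si)$, formula \eqref{eq2.C} gives
$\E\hat D(\si,u(t))\le e^{C\sqrt t/r}Z_t(\om)$. On the other hand,
$$
\frac{\hat D(\si,u)}{D(\si,u)}=\prod_{j\le0}(1-\theta_jy_j)^{-\al}
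\ge\exp\Big(\al\theta\sum_{j\le-r\sqrt t}y_j\Big).
$$
Now \eqref{eq3.D} follows from Jensen's inequality.
\end{proof}

\section{The scattering matrix}\label{sect4}

Fix $k\in\R$ and put $q=e^{ik/\sqrt t}$ and $\eps=q-1$. In this section the
constants may also depend on $k$. Thus $\eps=O(t^{-1/2})$.

\subsection{Definition}

For numbers $v,u\in[0,1]$ write $\la=\om(1-v)$ and
$$
\Pi(v,u)=\frac1{1-\la u}\begin{pmatrix}1\\u\end{pmatrix}
\begin{pmatrix}1&-\la\end{pmatrix},\qquad A(v,u)=1+\eps\,\Pi(v,u).
$$
The denominator is $H(v,u)$. The matrix $\Pi$ is a projection of rank one, so
$\det A=q$. We also have
\begin{equation}\label{eq4.A}
\Pi(v,u)\Pi(v',u)=\Pi(v',u),\qquad \Pi(v,u)\Pi(v,u')=\Pi(v,u).
\end{equation}

For sequences $v,u\in\X$ put $\Pi_j=\Pi(v_j,u_j)$ and $A_j=A(v_j,u_j)$. Far to
the left, $A_j$ equals $A_-:=A(0,0)$, which has the left eigenvectors
$(1,-\om)$ and $(0,1)$ with eigenvalues $q$ and $1$. Far to the right, $A_j$
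equals $A_+:=A(1,1)$, which has the right eigenvectors $(1,1)^\top$ and
$(0,1)^\top$ with eigenvalues $q$ and $1$. Hence, with
$M_n=A_{1-n}A_{2-n}\cdots A_n$, the matrix
$$
\begin{pmatrix}\sfa&\sfb\\ \sfc&\sfd\end{pmatrix}
:=\begin{pmatrix}q^{-n}&-\om q^{-n}\\0&1\end{pmatrix}M_n
\begin{pmatrix}q^{-n}&0\\q^{-n}&1\end{pmatrix}
$$
does not depend on $n$ once $n\ge\max(|u|,|v|)$. We call it the
\emph{scattering matrix} of the pair $(v,u)$. Its determinant is $1$.

Since $|q|=1$, each of $A_\pm$ is an isometry for a norm on $\mathbb C^2$ that
does not depend on $q$. On the corresponding half-line,
$\|A_j-A_\pm\|\le C|\eps|(|u_j-\si_j|+|v_j-\si_j|)$. Consequently,
\begin{equation}\label{eq4.B}
\|A_jA_{j+1}\cdots A_{j'}\|\le Ce^{C\W}\qquad\text{for all }j\le j'.
\end{equation}

\subsection{The two ends of the time interval}

For $y\in L^1(0,\infty)$ write
$$
\Phi[y](k)=1-i\om k\int_0^\infty e^{ikx}y(x)\,dx .
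$$

\begin{proposition}\label{prop4.A}
{\rm(i)} If $u=\si$, then $\sfc=1$.

{\rm(ii)} If $v=\si$, then
$(1-\om)\,\Phi[y^-_t](k)\,\Phi[y^+_t](-k)=1-\om\sfc$.
\end{proposition}

\begin{proof}
(i) In this case $(0,1)A_j=(0,1)$ for all $j\le0$, and
$A_j(1,1)^\top=q(1,1)^\top$ for all $j\ge1$.

(ii) In this case $(1,-\om)A_j=q(1,-\om)$ for all $j\le0$, and
$A_j(0,1)^\top=(0,1)^\top$ for all $j\ge1$. Hence $\sfb=-\om$ and
$$
\sfd=(0,1)A_{1-n}\cdots A_0(0,1)^\top,\qquad
\sfa=q^{-n}(1,-\om)A_1\cdots A_n(1,1)^\top .
$$
The second relation in \eqref{eq4.A} gives
$$
A_{1-n}\cdots A_0=1+\eps\sum_{j=1-n}^0q^{-j}\Pi_j,\qquad
A_1\cdots A_n=1+\eps\sum_{j=1}^nq^{n-j}\Pi_j .
$$
It follows that
\begin{gather*}
\sfd=1-\eps\om\sum_{j\le0}q^{-j}y_j=\Phi[y^-_t](k),\\
\sfa=1-\om+\eps\om\sum_{j\ge1}q^{-j}(1-u_j)=(1-\om)\,\Phi[y^+_t](-k).
\end{gather*}
The claim is now the identity $\sfa\sfd=1+\sfb\sfc$.
\end{proof}

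\subsection{The approximate Lax equation}

The next lemma is the central computation of the paper. It uses the notation of
\eqref{eq2.A}.

\begin{lemma}\label{lem4.A}
For $v,v',u,u'\in[0,1]$,
\begin{multline*}
\E\big[w\,A(v,U)A(v',U)\big]-\E\big[\wt w\,A(V,u)A(V,u')\big]\\
=\frac\eps2\big(A(v',u')-A(v,u)\big)+O\big(|\eps|^2\,|v'-v|\,|u'-u|\big).
\end{multline*}
\end{lemma}

\begin{proof}
The left side is a polynomial of degree two in $\eps$. Its constant term
vanishes by Lemma \ref{lem2.A}(i).

To treat the linear term, take a real $2\times2$ matrix $Y$. Apply
\eqref{eq2.B} to the function
$H_\eta(v,u)=(1,-\la)(1+\eta Y)(1,u)^\top$, which is affine in each variable
and is positive for small $\eta$. At $\eta=0$ we have
$\partial_\eta\log H_\eta=\operatorname{tr}(Y\Pi)$. Since $Y$ is arbitrary,
differentiation gives
$$
\E\big[w\,(\Pi(v,U)+\Pi(v',U))\big]=\E\big[\wt w\,(\Pi(V,u)+\Pi(V,u'))\big].
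$$
So the linear term vanishes too.

By \eqref{eq4.A}, the coefficient of $\eps^2$ is
$\E[w\,\Pi(v',U)]-\E[\wt w\,\Pi(V,u)]$. By \eqref{eq3.A}, it suffices to show
that this equals $\frac12(\Pi(v',u')-\Pi(v,u))$ when $v=v'$ and when $u=u'$.
In either variable, the entries of $\Pi$ are affine functions divided by $H$,
so Lemma \ref{lem2.A}(ii) applies to them. If $v=v'$, then $\wt w=1$ and the
coefficient is
$$
\tfrac12\big(\Pi(v,u)+\Pi(v,u')\big)-\Pi(v,u).
$$
If $u=u'$, then $w=1$ and the coefficient is
$$
\Pi(v',u)-\tfrac12\big(\Pi(v,u)+\Pi(v',u)\big).
$$
Both expressions have the required value.
\end{proof}

\begin{proposition}\label{prop4.B}
As $t\to\infty$, we have $\big\langle|\sfc-e^{-k^2/2}|^2\big\rangle_t\to0$.
\end{proposition}

\begin{proof}
Step 1. Define $\A f=D^{-1}(L_u-L_v)(Df)$. By \eqref{eq2.C},
$\frac d{ds}\langle f\rangle_s=\langle\A f\rangle_s$. Explicitly,
\begin{equation}\label{eq4.C}
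\A f=\sum_j\Big(\E\big[w_jf(v,u^{(j)})\big]-\E\big[\wt w_jf(v^{(j)},u)\big]\Big).
\end{equation}
Since $\E w_j=\E\wt w_j$, we may subtract $f(v,u)$ from the values of $f$ in
both expectations. Thus $\A$ is a difference of two Markov generators. It kills
constants, and
\begin{equation}\label{eq4.D}
\A|f|^2\le2\Re(\bar f\,\A f)+\sum_j\E\big[w_j\,|f(v,u^{(j)})-f(v,u)|^2\big].
\end{equation}

Step 2. Take $n>\max(|u|,|v|)$. This $n$ can be used to compute $\sfc$ at
$(v,u)$ and at all the pairs appearing in \eqref{eq4.C}. Let $M_n^{[j]}$ be the
product $M_n$ with the factor $A_j$ omitted. By Lemma \ref{lem4.A}, the main
term contributed by the bond $(j,j+1)$ to $\A M_n$ is
$\frac\eps2(M_n^{[j]}-M_n^{[j+1]})$. The sum over $1-n\le j\le n-1$ telescopes
to
$$
\frac\eps2\big(A_-^{-1}M_n-M_nA_+^{-1}\big).
$$
The corresponding contribution to $\A\sfc$ is
$$
\frac\eps2(1-q^{-1})\,\sfc=-\mu\sfc,\qquad \mu:=1-\cos(k/\sqrt t).
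$$
We estimate the remainders by \eqref{eq4.B} and use
$\sum_j\nabla u_j\nabla v_j\le R(u)+R(v)$. This gives
\begin{equation}\label{eq4.E}
|\A\sfc+\mu\sfc|\le Ct^{-1}(R(u)+R(v))\,e^{C\W}.
\end{equation}

Step 3. By \eqref{eq4.B} again,
$$
|\sfc|\le Ce^{C\W},\qquad
|\sfc(v,u^{(j)})-\sfc(v,u)|\le Ct^{-1/2}\,\nabla u_j\,e^{C\W}.
$$
Also, the weights $w_j$ are bounded. Apply \eqref{eq4.D} and \eqref{eq4.E} to
$f_s=\sfc-e^{-\mu s}$. We obtain
$$
(\partial_s+\A)|f_s|^2\le-2\mu|f_s|^2+Ct^{-1}(R(u)+R(v))\,e^{C\W}.
$$
Here $\mu\ge0$, and $\langle|f_0|^2\rangle_0=0$ by Proposition
\ref{prop4.A}(i). Integrating over $s$ and using Proposition \ref{prop3.B}, we
get $\langle|f_t|^2\rangle_t\to0$. Finally, $\mu t\to k^2/2$.
\end{proof}

\begin{corollary}\label{cor4.A}
Let $(y^-,y^+)$ be a subsequential limit in law of $(y^-_t,y^+_t)$ under
$\langle\cdot\rangle_t$, as $t\to\infty$. Then, almost surely,
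$y^\pm\in\mathcal Y$ and
\begin{equation}\label{eq4.F}
\Phi[y^-](k)\,\Phi[y^+](-k)=\frac{1-\om e^{-k^2/2}}{1-\om}
\qquad\text{for all }k\in\R .
\end{equation}
\end{corollary}

\begin{proof}
The map $y\mapsto\Phi[y](k)$ is continuous on $L^1$. So Propositions
\ref{prop4.A}(ii) and \ref{prop4.B} give \eqref{eq4.F} almost surely for all
rational $k$. Both sides are continuous in $k$.
\end{proof}

\section{The factorization problem}\label{sect5}

This section is deterministic. Let $\Psi_\om(k)$ denote the right side of
\eqref{eq1.D}. Since $\nu_\om$ is an even Schwartz function, $\Psi_\om$ and
$1/\Psi_\om$ are bounded and analytic in the upper half-plane, and
$\Psi_\om(k)\Psi_\om(-k)$ equals the right side of \eqref{eq4.F}. Moreover,
\begin{equation}\label{eq5.A}
\Psi_\om'(0)=-i\int_0^\infty x\,\nu_\om(x)\,dx=-i\om F'(\om).
\end{equation}
Indeed, for $|\om|<1$ we have
$\nu_\om(x)=\sum_{n\ge1}\frac{\om^n}n(2\pi n)^{-1/2}e^{-x^2/2n}$. So the
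integral in \eqref{eq5.A} and $\om F'(\om)$ both equal
$\sum_{n\ge1}(2\pi n)^{-1/2}\om^n$. Both are analytic in
$\om\in\mathbb C\setminus[1,\infty)$, which proves \eqref{eq5.A} for all
$\om<1$.

\begin{proposition}\label{prop5.A}
For every $K\ge1$ there is $\delta_K>0$ with the following property. Let
$\om\in[-K,1)$, $\om\ne0$, and let $y^\pm\in\mathcal Y$ satisfy \eqref{eq4.F}.
Then one of the following holds:

{\rm(a)} $\Phi[y^-]=\Phi[y^+]=\Psi_\om$ and $\int y^-=F'(\om)$;

{\rm(b)} $\om<0$ and $\int y^-\ge F'(\om)+\delta_K$.
\end{proposition}

\begin{proof}
Write $\Phi_\pm=\Phi[y^\pm]$. Integration by parts gives
\begin{equation}\label{eq5.B}
\Phi_\pm(k)=1+\om\int_{(0,\infty)}(1-e^{ikx})\,(-dy^\pm(x)),
\end{equation}
where $-dy^\pm$ is a finite positive measure. So $\Phi_\pm$ is bounded and
analytic in the upper half-plane, and continuous up to the boundary. By
\eqref{eq4.F} it has no real zeros. Define
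$$
\psi(k)=\frac{\Phi_-(k)}{\Psi_\om(k)}\quad(\Im k\ge0),\qquad
\psi(k)=\frac{\Psi_\om(-k)}{\Phi_+(-k)}\quad(\Im k\le0).
$$
The two definitions agree on $\R$. Hence $\psi$ is meromorphic in $\mathbb C$,
with
\begin{equation}\label{eq5.C}
\psi(0)=1,\qquad\psi'(0)=-i\om\Big(\int y^--F'(\om)\Big).
\end{equation}
If $\psi\equiv1$, then (a) holds.

Step 1. Let $\om>0$. By \eqref{eq5.B}, $\Re\Phi_\pm\ge1$ in the upper
half-plane. So $\psi$ is entire and bounded, and $\psi\equiv1$.

Step 2. Let $\om<0$. By \eqref{eq5.B}, $\Phi_\pm$ is now the characteristic
function of a probability measure $\rho_\pm$ on $[0,\infty)$, and
$$
\rho_\pm(\{0\})=1+\om y^\pm(0+)\ge\frac1{1-\om}.
$$
Let $\gamma$ be the standard Gaussian measure. By \eqref{eq4.F}, the
convolution of $\rho_-$ with the reflection of $\rho_+$ is
$(\delta_0+|\om|\gamma)/(1-\om)$. Keeping only the atom at $0$ in one factor,
we see that $\rho_\pm\le|\om|\gamma$ on $(0,\infty)$.

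This has three consequences. The functions $\Phi_\pm$ are entire, so
\eqref{eq4.F} holds for complex $k$. By the Riemann--Lebesgue lemma,
$\Phi_\pm(k)\to\rho_\pm(\{0\})$ as $k\to\infty$ in the closed upper half-plane.
And $|\Phi_\pm(k)-\rho_\pm(\{0\})|\le|\om|/\Im k$, so there are no zeros with
$\Im k>K(1+K)$.

Step 3. Let $z$ be a zero of $\Phi_-$ or $\Phi_+$ with $\Im z>0$. Then
$e^{z^2/2}=\om$. This implies
$$
|z|^2=2\log|\om|+2(\Im z)^2,\qquad |\Re z|\,\Im z\ge\pi .
$$
By Step 2, $|z|\le r_K$ for a constant $r_K$. Then $\Im z\ge\pi/r_K$, and so
\begin{equation}\label{eq5.D}
\Im(-1/z)=\Im z/|z|^2\ge\pi/r_K^3 .
\end{equation}

Step 4. By Step 2, $\psi$ is bounded near infinity, so it is rational. Let
$\mathcal Z_\pm$ be the finite multiset of zeros of $\Phi_\pm$ in the upper
half-plane. Then
$$
\psi(k)=\frac{\prod_{z\in\mathcal Z_-}(1-k/z)}{\prod_{z\in\mathcal Z_+}(1+k/z)},
\qquad
\psi'(0)=-\sum_{z\in\mathcal Z_-}\frac1z-\sum_{z\in\mathcal Z_+}\frac1z .
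$$
If there are no such zeros, then $\psi\equiv1$. Otherwise we compare imaginary
parts with \eqref{eq5.C} and use \eqref{eq5.D}. This gives (b) with
$\delta_K=\pi/(Kr_K^3)$.
\end{proof}

\section{Proof of the main theorems}\label{sect6}

\subsection{The limit for the averaging process}

\begin{proposition}\label{prop6.A}
For every $\om<1$ we have $t^{-1/2}\log Z_t(\om)\to\al F(\om)$. If $\om\ne0$,
then \eqref{eq1.D} has a unique solution $y_\om\in L^1(0,\infty)$, and both
$y^-_t$ and $y^+_t$ converge to $y_\om$ in $L^1$, in probability under
$\langle\cdot\rangle_t$.
\end{proposition}

\begin{proof}
Step 1. Put $f_t(\om)=(\al\sqrt t)^{-1}\log Z_t(\om)$. The function
$\om\mapsto\log G_{\om,0}(u)$ is convex, so $f_t$ is convex by H\"older's
inequality. By Proposition \ref{prop3.A}, every sequence $t\to\infty$ has a
subsequence along which $f_t$ converges on $(-\infty,1)$ to a finite convex
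function $f$, with $f(0)=0$. We fix such a subsequence and prove that $f=F$.

Step 2. Fix $\om\ne0$. By Proposition \ref{prop3.C}, the pair $(y^-_t,y^+_t)$
has a limit in law $(y^-,y^+)$ along a further subsequence. We have
$\partial_\om\log G_{\om,0}=\al\sqrt t\int y^-_t$. By convexity, for every
$\eta<1-\om$,
$$
\Big\langle\exp\Big(\al\eta\sqrt t\int y^-_t\Big)\Big\rangle_t
\le\exp\Big(\al\sqrt t\,\big(f_t(\om+\eta)-f_t(\om)\big)\Big).
$$
Apply Chebyshev's inequality with small $\eta$ of either sign. It shows that,
almost surely,
\begin{equation}\label{eq6.A}
f'_-(\om)\le\int y^-\le f'_+(\om),
\end{equation}
where $f'_\pm$ are the one-sided derivatives.

Step 3. For $\om\in(0,1)$, Corollary \ref{cor4.A} and Proposition \ref{prop5.A}
give $\int y^-=F'(\om)$. By \eqref{eq6.A}, $f'=F'$ wherever $f$ is
differentiable on $(0,1)$. Hence $f=F$ on $[0,1)$.

Step 4. Let $\om_0=\inf\{\om\le0: f=F\text{ on }[\om,1)\}$, and suppose that
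$\om_0$ is finite. Take $K=|\om_0|+1$. For all $\om<\om_0$ close enough to
$\om_0$, the convexity of $f$ and the continuity of $F'$ give
$$
f'_+(\om)\le f'_+(\om_0)=F'(\om_0)<F'(\om)+\delta_K .
$$
By \eqref{eq6.A}, this excludes alternative (b) of Proposition \ref{prop5.A}.
As in Step 3, it follows that $f=F$ on a left neighborhood of $\om_0$, which is
a contradiction. So $f=F$ everywhere. The subsequence was arbitrary, so
$f_t\to F$.

Step 5. Now \eqref{eq6.A} says that $\int y^-=F'(\om)$ for every subsequential
limit. Therefore alternative (a) holds almost surely, that is, both $y^-$ and
$y^+$ solve \eqref{eq1.D}. In particular, a solution exists. It is unique
because \eqref{eq1.D} determines its Fourier transform. This proves the second
claim.
\end{proof}

\subsection{Return to the KMP chain}

\begin{proof}[Proof of Theorem \ref{thm1.A}]
Claim (i) follows from Propositions \ref{prop2.C} and \ref{prop6.A}.

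For (ii) we use the G\"artner--Ellis argument. The function
$g(\chi)=\al F(\om(\chi))$ is convex and smooth on $J$, and $0\in J$. At the
two ends of $J$ we have $\om\to1$ and $d\om/d\chi\to\pm(T_-+T_+)$, while
$F'(\om)\to\infty$ as $\om\to1$. Hence $g'$ maps $J$ onto $\R$.

The upper bound follows from Chebyshev's inequality with $\chi\in J$. For the
lower bound, given $x\in\R$ choose $\chi\in J$ with $g'(\chi)=x$. By (i) and
Chebyshev's inequality, $Q_t/\sqrt t\to x$ in $\PP^\chi_t$-probability.
Removing the tilt, we get
$$
\liminf_{t\to\infty}\frac1{\sqrt t}\log\PP\big(|Q_t/\sqrt t-x|<\eta\big)
\ge-\chi x+g(\chi)-|\chi|\eta=-I(x)-|\chi|\eta
$$
for every $\eta>0$. This is the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.B}]
By Proposition \ref{prop2.C}, the law of $\zeta(t)$ under $\PP^\chi_t$ is
obtained by sampling $u$ from $\langle\cdot\rangle_t$ and then $\zeta$ from
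$\La(\tau(u),\,\cdot\,)$. Given $u$, the energies are independent, with means
$\al\tau_j(u)$ and uniformly bounded variances. So the sum in the theorem
differs from $\al t^{-1/2}\sum_j\varphi(j/\sqrt t)\tau_j(u)$ by a centered
variable with variance $O(t^{-1/2})$. It remains to apply Proposition
\ref{prop6.A}.
\end{proof}

\section{Remarks on the particle model}\label{sect7}

The KMP chain has a version with particles in place of energy. When the bond
$(j,j+1)$ rings with mark $\be$, each particle on these two sites independently
goes to $j$ with probability $\be$ and to $j+1$ otherwise. For $\al=1$ this is
the dual process of \cite{KMP}. It is intertwined with the energy chain by the
Poisson link, the basic example of \cite{BO13}, applied at every site; see also
\cite{DFG}.

Place a Poisson number of particles with mean $\zeta_j(0)$ at each site $j$.
The occupation numbers are then independent and negative binomial, with means
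$\al T_j$. Let $Q'_t$ be the net number of particles passed from site $0$ to
site $1$ during $[0,t]$.

\begin{corollary}
Suppose that $a=T_-(e^\chi-1)$ and $b=T_+(e^{-\chi}-1)$ are both less than $1$.
Then
$$
\lim_{t\to\infty}\frac1{\sqrt t}\log\E\,e^{\chi Q'_t}=\al F(a+b-ab).
$$
\end{corollary}

\begin{proof}
Given the rings and their marks, the particles move independently. Let $u_j$ be
the conditional probability that a particle starting at $j$ is in $[1,\infty)$
at time $t$. As in \eqref{eq2.G}, the sequence $(u_j)$ has the law of $u(t)$.
Average first over the Poisson variables and then over $\zeta(0)$. This gives
\begin{align*}
\E\,e^{\chi Q'_t}
&=\E\exp\Big((e^\chi-1)\sum_{j\le0}\zeta_j(0)u_j
+(e^{-\chi}-1)\sum_{j\ge1}\zeta_j(0)(1-u_j)\Big)\\
&=\E\,G_{a,b}(u(t)).
\end{align*}
By Proposition \ref{prop2.B} this equals $Z_t(a+b-ab)$, and Proposition
\ref{prop6.A} applies.
\end{proof}

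\end{document}
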